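\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbE}{{\mathbb E}}
\newcommand{\bbF}{{\mathbb F}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\frakp}{{\mathfrak p}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ur}{{\textnormal{ur}}}

\begin{document}

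\title[Kummer varieties over global function fields]{An unconditional Hasse principle for Kummer varieties over global function fields and simultaneous twists of rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a global function field of odd characteristic. We prove the Hasse principle for Kummer varieties attached to $2$-coverings of products of elliptic curves over $K$, under the genericity conditions of Harpaz and Skorobogatov. In dimension two these are K3 surfaces $z^2=g_1(x)g_2(y)$. The theorem of Harpaz and Skorobogatov, over number fields, assumes the finiteness of Tate-Shafarevich groups. This finiteness is open over $K$ as well, and we do not assume it. Its place is taken by a simultaneous non-vanishing theorem for the central derivatives of quadratic twists of any number of elliptic curves, which rests on a statement about $2$-adic functions on an infinite elementary $2$-group. We also give an application to zero-cycles.
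\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Overview}

\subsubsection{}

A variety over a global field $K$ satisfies the Hasse principle if it has a $K$-point as soon as it has a point over every completion of $K$. Conics satisfy it. The simplest varieties which may fail it are the curves of genus one $$d y^2=g(x),$$ where $g$ is a quartic polynomial and $d\in K^{\times}$. Their failure is recorded by the Tate-Shafarevich group of the Jacobian.

\subsubsection{}

Take now two quartics $g_1,g_2$, and ask whether there is some $d$ for which both curves $dy^2=g_i(x)$ have rational points. Eliminating $d$ gives the surface $$z^2=g_1(x_1)g_2(x_2).$$ Its minimal smooth projective model is a Kummer surface, and so a K3 surface. With $n$ quartics one gets in the same way a Kummer variety of dimension $n$. Since $d$ is free to vary, one expects better behaviour than for a single curve. Indeed, Skorobogatov has conjectured (\cite{Sk}) that for K3 surfaces over number fields the Brauer-Manin obstruction is the only obstruction to the Hasse principle.

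\subsubsection{}

The main approach to this problem is a method of Swinnerton-Dyer (\cite{CoSkSw}, \cite{Sw}). It was applied to Kummer surfaces by Skorobogatov and Swinnerton-Dyer (\cite{SkSw}), and developed in \cite{HaSk}, \cite{Ha}, \cite{Mo}. The result closest to ours is that of Harpaz and Skorobogatov (\cite[Theorem A]{HaSk}). They treat the surface above over a number field, when the $g_i$ have Galois group $S_4$ and there are places $w_1,w_2$ with $w_i(\disc g_l)=\delta_{il}$. They find $d$ for which both curves are everywhere locally soluble and both Jacobians have a $2$-Selmer group of order $2$. To conclude that there are rational points, they assume that the relevant Tate-Shafarevich groups are finite. All the works just listed make an assumption of this kind, and removing it is a basic problem of the subject.

\subsubsection{}

Let us pass to a global function field. The finiteness assumption is now equivalent to the Tate conjecture for elliptic surfaces, which is open. It is known for isotrivial curves, and Colliot-Th\'el\`ene (\cite{Co}) used this to make the method unconditional for diagonal cubic surfaces. It is also known in analytic rank at most one (\cite{Ta}, \cite{Ul1}, \cite{Qi}). But a small Selmer group is not known to force a small analytic rank: the former controls an eigenspace of Frobenius, whereas the latter is the dimension of the generalized eigenspace. Thus the difficulty remains for Kummer surfaces. (For recent work on weak approximation on a constant K3 surface over such a field, see \cite{Va}.)

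\subsubsection{}

We remove the assumption over global function fields of odd characteristic, in all dimensions and with no condition on the size of the field of constants. The following is Corollary \ref{cor Hasse} of the more precise Theorem \ref{thm main}.

\begin{theorem*}
Let $K$ be a global function field of odd characteristic, let $n\ge 2$, and let $g_1,\dots,g_n\in K[x]$ be separable quartics whose cubic resolvents are irreducible. Suppose that there are places $w_1,\dots,w_n$, at which all the $g_l$ are integral, with $w_i(\disc g_l)=\delta_{il}$. If the associated Kummer variety has a point over every completion of $K$, then its $K$-points are Zariski dense.
\end{theorem*}

Over $\bbF_q(t)$, the conditions on the quartics hold for $100\%$ of all tuples (Corollary \ref{cor density}).

\subsubsection{}

The descent part of the proof follows \cite{HaSk} and Mazur and Rubin (\cite{MaRu}). It leaves us with an infinite group of quadratic twists, on which all the Selmer groups are constant and of order $2$. These twists ramify only at places where Frobenius acts on the $2$-torsion with order $3$. Such places also appear in \cite{OnSk} and \cite{KrLi}, and we call them silent, as in \cite{AlBhHoSh}. The explicit formula, used in the manner of \cite{Go}, \cite{Br}, \cite{He}, shows that each curve separately has analytic rank one for some of these twists. The proportion it yields is too small to handle even two curves at once.

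The new step is the passage from one curve to several. Suitably normalized, the central derivative is a $2$-adic function on the group of twists whose $i$-fold differences are divisible by $2^i$. We show that a product of such functions is non-zero if none of them vanishes on a whole coset of a subgroup of finite index, and we prove a rank bound which holds on every such coset. Divisibilities of this type underlie Zhao's induction method (\cite{Zh}), and Ramsey-type arguments on families of twists occur in the work of Smith (\cite{Sm}). Our argument also uses a theorem of Kaufman and Lovett (\cite{KaLo}) on polynomials over finite fields.

\subsubsection{}

We do not obtain the function field analogue of Skorobogatov's conjecture in full. The abelian variety has to be a product of elliptic curves with large Galois action on the $2$-torsion, and a condition on root numbers is needed (the places $w_i$ serve to ensure it). We prove nothing about number fields.

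\subsection{Contents}

\subsubsection{}

\S\ref{sec regular} introduces regular functions on an elementary $2$-group and states the proposition on their products. It involves no arithmetic.

\subsubsection{}

\S\ref{sec Kummer} defines the Kummer varieties and the signs of their local points, and states the main theorem.

\subsubsection{}

\S\ref{sec twisting} collects the statements about Selmer groups and $L$-functions of twists that we need. It ends with the simultaneous non-vanishing result.

\subsubsection{}

The main theorem is deduced in \S\ref{sec proof main}. Its consequences for the Hasse principle and for zero-cycles are drawn in \S\ref{sec applications}.

\subsubsection{}

The statements of \S\ref{sec twisting} are proved in \S\ref{sec proofs}, and the proposition of \S\ref{sec regular} is proved in \S\ref{sec products}.

\subsection{Standing notation and conventions}

\subsubsection{}

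$K$ is a global function field with field of constants $\bbF_q$, where $q$ is odd. The absolute Galois group of a field $F$ is $G_F$. A place $v$ of $K$ is identified with its normalized valuation. We write $K_v$ for the completion, $q_v:=q^{\deg v}$, and $(\cdot,\cdot)_v$ for the Hilbert symbol.

\subsubsection{}

We identify $d\in K^{\times}/K^{\times 2}$ with the character $\chi_d$ of order at most $2$ that it defines. We set $\chi_d(v)$ equal to $0$ if $v(d)$ is odd, to $1$ if $d$ is a square in $K_v$, and to $-1$ otherwise. The corresponding twist of an elliptic curve $E$ is $E^d$ or $E^{\chi_d}$, and $E^d[2]$ is always identified with $E[2]$.

\subsubsection{}

The phrase ``the Frobenius at $\frakp$ is $\sigma$'' refers to a suitable choice of a place above $\frakp$. The symbol $\bbE$ denotes the average over a finite set.

\section{Regular functions on an elementary $2$-group}\label{sec regular}

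Here we isolate the abstract statement which lets us treat several curves at once. In this section $B$ is a countable $\bbF_2$-vector space.

\subsection{Regular functions}

\subsubsection{}

A function $f:B\to\bbZ_2$ is \textbf{regular} if its restriction to every finite subgroup is a $\bbZ_2$-linear combination of characters of that subgroup. Regular functions form a ring.

\subsubsection{}\label{sssec differences}

For $y\in B$ put $(\partial_y f)(x):=f(x+y)-f(x)$. A character $\psi$ satisfies $\partial_y\psi=(\psi(y)-1)\psi$, and $\psi(y)-1$ is even. Hence, for regular $f$ and arbitrary $y_1,\dots,y_i\in B$, the function $\partial_{y_1}\cdots\partial_{y_i}f$ takes values in $2^i\bbZ_2$.

\subsection{Products}

\subsubsection{}

A subset of $B$ is \textbf{dense} if it meets every coset of every subgroup of finite index. The \textbf{support} of a function is the set of points where it is non-zero.

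\subsubsection{}

The ring of regular functions has zero divisors, since $(1+\psi)(1-\psi)=0$ for a character $\psi$. Each of these two factors vanishes on a coset of finite index. This turns out to be true of every zero divisor.

\begin{proposition}\label{prop product}
Let $f,f'$ be regular functions on $B$. If $f\neq 0$ and the support of $f'$ is dense, then $ff'\neq0$.
\end{proposition}

\begin{proof}
See \S\ref{sec products}.
\end{proof}

By induction on $n$ we get:

\begin{corollary}\label{cor product}
If $f_1,\dots,f_n$ are regular functions on $B$ with dense supports, then their supports have a common point.
\end{corollary}

\section{Rational points on Kummer varieties}\label{sec Kummer}

The goal of this section is to state Theorem \ref{thm main}. We fix $n\ge2$ and separable polynomials $g_1,\dots,g_n\in K[x]$ of degree $4$.

\subsection{The varieties}

\subsubsection{}\label{sssec alpha}

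For a field $F\supset K$ and $d\in F^{\times}$, let $T_i^d$ be the smooth projective curve over $F$ given by $dy^2=g_i(x)$. Let $E_i$ be the Jacobian of $T_i^1$ and put $M_i:=E_i[2]$. The field $K(M_i)$ is the splitting field of the cubic resolvent of $g_i$. The roots of $g_i$, viewed as the points with $y=0$, form a torsor under $M_i$. We denote its class by $\alpha_i\in H^1(K,M_i)$.

The curve $T_i^d$ is the $E_i^d$-torsor induced from this torsor. Therefore $T_i^d(F)\neq\emptyset$ if and only if $\alpha_i$ lies in the image of the Kummer map $E_i^d(F)/2\to H^1(F,M_i)$.

\subsubsection{}

Blow up the fixed points of the involution of $T_1^1\times\dots\times T_n^1$ which changes the signs of all the $y$-coordinates, and divide by the involution. The result is the \textbf{Kummer variety} $X$. It is smooth and projective, and it has the dense open subset $$X^{\circ}:\quad z_i^2=g_1(x_1)g_i(x_i)\neq0\qquad(2\le i\le n).$$ By the implicit function theorem, $X(K_v)\neq\emptyset$ if and only if $X^{\circ}(K_v)\neq\emptyset$.

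\subsubsection{}\label{sssec cover}

For $P\in X^{\circ}(F)$, the elements $g_i(x_i)$ have a common class $d(P)\in F^{\times}/F^{\times2}$. The formulas $z_i=dy_1y_i$ define a double cover of $X^{\circ}$ by a dense open subset of $\prod_iT_i^d$. The image of its $F$-points is the set of $P$ with $d(P)=d$.

\subsection{Genericity and signs}

\subsubsection{}

An elliptic curve $E$ over $K$ is \textbf{big} if $G_K\to GL(E[2])\cong S_3$ is surjective. The tuple $(g_i)$ is \textbf{generic} if all the $E_i$ are big and $3^n$ divides $[K(M_1,\dots,M_n):K]$. For $n=2$ this says that the two cubic resolvents have Galois group $S_3$ and different splitting fields.

\subsubsection{}\label{sssec signs}

Let $W_v(E)$ be the local root number of an elliptic curve $E$ over $K_v$. It equals $-1$ for split multiplicative reduction and $1$ for non-split multiplicative reduction. If $E$ has good reduction, then $W_v(E^d)=(-1,d)_v$ for all $d\in K_v^{\times}$. We put $$\epsilon_{i,v}(d):=(-1,d)_v\cdot W_v(E_i^d).$$ This is identically $1$ when $E_i$ has good reduction at $v$. For $d\in K^{\times}$, Hilbert reciprocity shows that $\prod_v\epsilon_{i,v}(d)$ is the global root number of $E_i^d$.

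\subsubsection{}

A family $(P_v)\in\prod_vX^{\circ}(K_v)$ is \textbf{odd} if $$\prod_v\epsilon_{i,v}(d(P_v))=-1\qquad\text{for }i=1,\dots,n.$$

\subsection{The main theorem}

\subsubsection{}

Our main result is as follows.

\begin{theorem}\label{thm main}
Suppose that $(g_i)$ is generic, and let $(P_v)$ be an odd family of local points. Let $S_0$ be a finite set of places. Then the points $P\in X^{\circ}(K)$ which satisfy $d(P)=d(P_v)$ in $K_v^{\times}/K_v^{\times2}$ for all $v\in S_0$ are Zariski dense in $X$.
\end{theorem}

\subsubsection{}\label{sssec unfold}

By \S\ref{sssec cover}, it is enough to find one $d\in K^{\times}$, with the prescribed classes at the places of $S_0$, such that all the sets $T_i^d(K)$ are infinite. We will find $d$ for which each $T_i^d$ is an elliptic curve of rank one.

\section{Selmer groups and $L$-functions in families of twists}\label{sec twisting}

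This section lists the ingredients of the proof. Those in \S\ref{ssec known} are quoted from the literature.

\subsection{Known results}\label{ssec known}

\subsubsection{}\label{sssec L}

Let $E$ be a big elliptic curve over $K$; its twists are then big too. Write $$L(E,u)=\prod_vQ_v(u^{\deg v})^{-1},\qquad Q_v\in\bbZ[T],$$ so that $Q_v(T)=1-a_vT+q_vT^2$ at the places of good reduction.

The geometric Galois group $G_{K\overline{\bbF}_q}$ contains the commutator subgroup of $G_K$. So it contains an element $\gamma$ which acts on $E[2]$ with order $3$. The characteristic polynomial of $\gamma$ on the $2$-adic Tate module is $T^2+T+1$ modulo $2$, and hence there are no geometric invariants or coinvariants.

By the theorems of Grothendieck and Deligne (\cite{De1}, \cite{De2}; see \cite{Ul2}), $L(E,u)$ is then a polynomial, and its reciprocal roots have absolute value $q$. Its degree is the degree of the conductor of $E$ plus a constant depending on $K$. The \textbf{analytic rank} $r(E)$ is its order of vanishing at $u=q^{-1}$, and $(-1)^{r(E)}=\prod_vW_v(E)$.

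\subsubsection{}

We write $\Sel(E)\subset H^1(K,E[2])$ for the $2$-Selmer group.

\begin{theorem}\label{thm parity}
If $E(K)[2]=0$, then $\dim_{\bbF_2}\Sel(E)\equiv r(E)\pmod 2$.
\end{theorem}

Indeed, Trihan and Yasuda (\cite{TrYa}) prove that $r(E)$ has the parity of the corank of the $2^{\infty}$-Selmer group. This corank differs from $\dim\Sel(E)$ by an even number, because the Cassels-Tate pairing of an elliptic curve is alternating, and is non-degenerate modulo the divisible subgroup (\cite[\S I.6]{Mi}, \cite{PoSt}).

\subsubsection{}

The source of our rational points is the next theorem. It is proved by Qiu (\cite{Qi}), following a strategy of Ulmer (\cite{Ul1}).

\begin{theorem}\label{thm rank one}
If $E$ is an elliptic curve over $K$ with $r(E)=1$, then $E(K)$ has rank one.
\end{theorem}

\subsection{Twisting characters}

\subsubsection{}

A finite non-empty set $S$ of places is \textbf{large} if the ring $\calO_S$ of $S$-integers is a principal ideal domain. Every finite set of places is contained in a large one. For large $S$, let $R_S$ be the extension of $K$ generated by the square roots of the elements of $\calO_S^{\times}$. It is finite, and unramified outside $S$.

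\begin{claim}\label{clm characters}
Let $S$ be large and let $d_v\in K_v^{\times}$ be given for $v\in S$. There is $\sigma\in\Gal(R_S/K)$, trivial if all the $d_v$ are squares, with the following property. For every $\frakp\notin S$ with Frobenius $\sigma$ there is $d\in K^{\times}$ such that $d/d_v$ is a square for all $v\in S$, and $\frakp$ is the only place outside $S$ at which $d$ has odd valuation.
\end{claim}

\begin{proof}
See \S\ref{ssec proof characters}.
\end{proof}

\subsubsection{}

In particular, if $\frakp\notin S$ splits completely in $R_S$, there is a quadratic character which is trivial at the places of $S$ and ramified exactly at $\frakp$. We fix one and call it $\chi_{\frakp}$.

\subsection{Descent}

Here $(g_i)$, $(P_v)$ and $S_0$ are as in Theorem \ref{thm main}.

\subsubsection{}\label{sssec Sylow}

For large $S$ put $F_S:=R_S(M_1,\dots,M_n)$. The group $\Gal(F_S/K)$ is a subgroup of $\Gal(R_S/K)\times S_3^n$ of order divisible by $3^n$. So it contains the unique Sylow $3$-subgroup $\{1\}\times A_3^n$ of that product.

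\subsubsection{}

Call $d\in K^{\times}$ \textbf{admissible} if $d=d(P_v)$ in $K_v^{\times}/K_v^{\times2}$ for all $v\in S_0$ and, for every $i$, the group $\Sel(E_i^d)$ contains $\alpha_i$ and has odd dimension.

\begin{claim}\label{clm descent}
There is an admissible $d$ with $\dim\Sel(E_i^d)=1$ for all $i$.
\end{claim}

\begin{proof}
See \S\ref{ssec proof descent}.
\end{proof}

\subsection{Silent families and simultaneous non-vanishing}

\subsubsection{}

Let $E$ be a big elliptic curve over $K$. A \textbf{silent family} for $E$ is a pair $(S,\Sigma)$ such that:
\begin{enumerate}
\item $S$ is large and contains the places of bad reduction of $E$.
\item $\Sigma$ is a set of places outside $S$, of positive Dirichlet density.
\item Every $\frakp\in\Sigma$ splits completely in $R_S$, and its Frobenius acts on $E[2]$ with order $3$.
\end{enumerate}
We denote by $B_{\Sigma}$ the group of characters generated by the $\chi_{\frakp}$ with $\frakp\in\Sigma$. These form an $\bbF_2$-basis of $B_{\Sigma}$, and so \S\ref{sec regular} applies to it.

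\subsubsection{}

The two hypotheses of Corollary \ref{cor product} are supplied by the next two statements.

\begin{claim}\label{clm regular}
Let $(S,\Sigma)$ be a silent family for a big curve $E$.
\begin{enumerate}
\item We have $\Sel(E^{\chi})=\Sel(E)$ for all $\chi\in B_{\Sigma}$.
\item If $\dim\Sel(E)$ is odd, then $\{\chi\in B_{\Sigma}: r(E^{\chi})=1\}$ is the support of a regular function.
\end{enumerate}
\end{claim}

\begin{proof}
See \S\ref{ssec proof regular}.
\end{proof}

\begin{proposition}\label{prop rank}
Let $(S,\Sigma)$ be a silent family for a big curve $E$. Then $\{\chi\in B_{\Sigma}: r(E^{\chi})\le2\}$ is dense in $B_{\Sigma}$.
\end{proposition}

\begin{proof}
See \S\ref{ssec proof rank}.
\end{proof}

\subsubsection{}

Together they give:

\begin{corollary}[simultaneous non-vanishing]\label{cor simultaneous}
Consider finitely many big elliptic curves over $K$, whose $2$-Selmer groups have odd dimension, and a pair $(S,\Sigma)$ which is a silent family for each of them. Then there is $\chi\in B_{\Sigma}$ such that all their twists by $\chi$ have analytic rank one.
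\end{corollary}

\begin{proof}
Let $E$ be one of the curves. By Claim \ref{clm regular}(1) and Theorem \ref{thm parity}, $r(E^{\chi})$ is odd for all $\chi\in B_{\Sigma}$. So the set of $\chi$ with $r(E^{\chi})=1$ is dense, by Proposition \ref{prop rank}. It is the support of a regular function, by Claim \ref{clm regular}(2). Now apply Corollary \ref{cor product}.
\end{proof}

\section{Proof of Theorem \ref{thm main}}\label{sec proof main}

We keep the notation and the assumptions of the theorem.

\subsection{Choosing the twist}

\subsubsection{}

Let $d$ be as in Claim \ref{clm descent}. Choose a large $S$ containing $S_0$ and the places of bad reduction of all the $E_i^d$. By \S\ref{sssec Sylow}, there is an element of $\Gal(F_S/K)$ which is trivial on $R_S$ and has order $3$ on every $M_i$. Let $\Sigma$ be the set of places outside $S$ with this Frobenius. By Chebotarev's theorem, $(S,\Sigma)$ is a silent family for every $E_i^d$.

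\subsubsection{}

Corollary \ref{cor simultaneous} provides a character $\chi_e\in B_{\Sigma}$ such that $r(E_i^{de})=1$ for all $i$. The element $e$ is a square at the places of $S$, so $de$ has the prescribed classes at the places of $S_0$. By Claim \ref{clm regular}(1), the group $\Sel(E_i^{de})$ has dimension one and contains $\alpha_i$.

\subsection{Producing the points}

\subsubsection{}

By Theorem \ref{thm rank one}, $E_i^{de}(K)$ has rank one. The injection $$E_i^{de}(K)/2\to\Sel(E_i^{de})$$ is therefore onto, and its image contains $\alpha_i$. By \S\ref{sssec alpha}, $T_i^{de}$ has a $K$-point. So it is isomorphic to $E_i^{de}$, and it has infinitely many $K$-points. In view of \S\ref{sssec unfold}, the theorem is proved.

\section{The Hasse principle and zero-cycles}\label{sec applications}

To apply Theorem \ref{thm main} one needs an odd family. We show how to obtain one by changing an arbitrary family of local points at a few places.

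\subsection{Rational points}

\subsubsection{}

We begin with the theorem stated in the introduction.

\begin{corollary}\label{cor Hasse}
Suppose that the cubic resolvents of the $g_i$ are irreducible. Suppose also that there are places $w_1,\dots,w_n$, at which all the $g_l$ are integral, with $w_i(\disc g_l)=\delta_{il}$. If $X(K_v)\neq\emptyset$ for all $v$, then $X(K)$ is Zariski dense in $X$.
\end{corollary}

\begin{proof}
Fix $i$, put $w:=w_i$, and let $d\in K_w^{\times}$ be a unit. We view the $g_l$ as binary quartic forms. For $l\neq i$ the curve $T_l^d$ has good reduction at $w$. So it has a $K_w$-point, and $\epsilon_{l,w}(d)=1$.

Since $w(\disc g_i)=1$, the reduction of $g_i$ is a smooth point of the discriminant hypersurface. Thus it has one double root and two simple roots. The reduction of $T_i^d$ is then geometrically integral with one node. Its normalization has $q_w+1\ge4$ rational points, of which at most two lie over the node. By Hensel's lemma $T_i^d(K_w)\neq\emptyset$. Moreover $E_i^d$ has multiplicative reduction, which is split for exactly one of the two classes of units $d$.

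Hence both classes of units occur as $d(P_w)$ with $P_w\in X^{\circ}(K_w)$. Passing from one to the other changes the $i$-th sign and no other sign. Choosing $P_{w_1},\dots,P_{w_n}$ suitably, and the remaining $P_v$ arbitrarily, we get an odd family.

It remains to check genericity. An inertia group at $w_i$ acts trivially on $M_l$ for $l\neq i$. It contains an element acting on $M_i$ as a transposition, because $K(\sqrt{\disc g_i})$ is ramified at $w_i$. As the resolvent is irreducible, $E_i$ is big. The conjugates of that element generate the $i$-th factor of $S_3^n$, so $\Gal(K(M_1,\dots,M_n)/K)=S_3^n$. Theorem \ref{thm main} now applies.
\end{proof}

\subsubsection{}

These conditions hold almost always.

\begin{corollary}\label{cor density}
Let $K=\bbF_q(t)$. Consider the $n$-tuples of polynomials in $\bbF_q[t][x]$ of degree at most $4$ in $x$ and at most $b$ in $t$. The proportion of those which consist of separable quartics, and whose Kummer variety satisfies the Hasse principle, tends to $1$ as $b\to\infty$.
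\end{corollary}

\begin{proof}
Fix $i$. There is $c>0$ such that the following holds for all finite places $w$ of large degree, for a random tuple modulo $w^2$.

With probability at least $c$, the reduction of $g_i$ is a linear polynomial times an irreducible cubic. This forces $g_i$ to be a separable quartic with irreducible resolvent.

With probability at least $c/q_w$, we have $w(\disc g_l)=\delta_{il}$ for all $l$. Indeed, it suffices that the $g_l$ with $l\ne i$ reduce to separable quartics, that $g_i$ reduces to a quartic with one double root and two simple roots, and that $w(g_i(a))=1$ for a lift $a$ of the double root.

For any finite set of places and large $b$, the tuple is equidistributed modulo the product of their squares, so that events at different places are independent. The sum $\sum_w1/q_w$ diverges. Hence each of the two events occurs at some place with probability tending to $1$, and Corollary \ref{cor Hasse} applies.
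\end{proof}

\subsection{Zero-cycles}

\subsubsection{}

For zero-cycles a weaker condition on the bad places is enough. When $n=2$ it says, up to reordering, that the two $j$-invariants are non-constant and have different sets of poles.

\begin{corollary}
Suppose that $(g_i)$ is generic. Suppose also that for each $i$ there is a pole $w_i$ of $j(E_i)$ which is not a pole of $j(E_l)$ for any $l>i$. If $X(K_v)\neq\emptyset$ for all $v$, then $X$ has a zero-cycle of degree one.
\end{corollary}

\begin{proof}
The places $w_i$ are distinct. Choose a finite separable extension $N_i$ of $K_{w_i}$ over which every $g_l$ splits and every $E_l$ is semistable. Let $\ell\ge5$ be a prime larger than all the degrees $[N_i:K_{w_i}]$. By weak approximation and Krasner's lemma there is a separable extension $K'/K$ of degree $\ell$ which has, for each $i$, a place $w_i'$ over $w_i$ with completion $N_i$. Since $\ell$ is prime to $6$, the tuple stays generic over $K'$.

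Over $N_i$ every curve $T_l^d$ has a point, so both classes of units occur as $d(P_{w_i'})$. Passing from one to the other changes the $l$-th sign exactly when $w_i$ is a pole of $j(E_l)$. So it changes the $i$-th sign and none of the later ones. Making these choices in the order $i=n,\dots,1$, we get an odd family over $K'$. By Theorem \ref{thm main}, $X(K')\neq\emptyset$, so $X$ has a closed point of odd degree. The equations of $X^{\circ}$ show that it also has a closed point whose degree is a power of $2$.
\end{proof}

\section{Proofs}\label{sec proofs}

We now supply the arguments postponed in \S\ref{sec twisting}.

\subsection{Proof of Claim \ref{clm characters}}\label{ssec proof characters}

\subsubsection{}

By Kummer theory there is $\sigma\in\Gal(R_S/K)$ with $\sigma(\sqrt a)/\sqrt a=\prod_{v\in S}(d_v,a)_v$ for all $a\in\calO_S^{\times}$. Since $S$ is large, the idele class group of $K$ is $$\Big(\prod_{v\in S}K_v^{\times}\times\prod_{v\notin S}\calO_v^{\times}\Big)\Big/\calO_S^{\times}.$$ Consider the product of the characters $(d_v,\cdot)_v$ for $v\in S$ and of the non-trivial quadratic character of $\calO_{\frakp}^{\times}$. If the Frobenius at $\frakp$ is $\sigma$, this product is trivial on $\calO_S^{\times}$. Class field theory then gives the required $d$.

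\subsection{Proof of Claim \ref{clm descent}}\label{ssec proof descent}

\subsubsection{}\label{sssec local}

We first recall some local facts (compare \cite[\S2]{MaRu}). Let $E$ be an elliptic curve over $K_v$, put $M:=E[2]$, and let $\kappa_v(E)\subset H^1(K_v,M)$ be the image of the Kummer map. It is its own orthogonal complement for the local Tate pairing. This pairing is the same for all twists of $E$, since $M$ has only one non-degenerate alternating form. Suppose that $E$ has good reduction. Then:
\begin{enumerate}
\item[(a)] $\kappa_v(E)$ is the unramified subgroup $H^1_{\ur}(K_v,M)$.
\item[(b)] If Frobenius acts on $M$ with order $3$, then $H^1(K_v,M)=0$.
\item[(c)] If $E'$ is a ramified quadratic twist of $E$, then $\kappa_v(E')\cap H^1_{\ur}(K_v,M)=0$.
\end{enumerate}
Statement (a) is standard. In (b) we have $H^0=0$, hence $H^2=0$ by duality, and the Euler characteristic is trivial because the residue characteristic is odd.

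For (c), inertia acts on the $2$-adic Tate module of $E'$ through a non-trivial quadratic character. So $M$ is the whole $2$-primary torsion of $E'(K_v^{\ur})$. The group $E'(K_v)$ has an open subgroup of odd pro-order, so every class in $E'(K_v)/2$ is represented by some $t\in M$. If the Kummer class of $t$ is unramified, then $t=2t'$ with $t'\in E'(K_v^{\ur})$. Then $t'\in M$, and $t=0$.

\subsubsection{}

Next comes the lemma that allows us to choose Frobenius elements. A class in $H^1(K,M_i)$ restricts to a homomorphism on $G_{F_S}$, and so it can be evaluated there.

\begin{lemma}\label{lem evaluation}
Let $S$ be large and let $V_i\subset H^1(K,M_i)$ be finite subgroups. Then the evaluation map $G_{F_S}\to\bigoplus_i\Hom(V_i,M_i)$ is surjective.
\end{lemma}

\begin{proof}
Put $\Gamma:=\Gal(F_S/K)$. Its normal subgroup $A_3^n$ has odd order and no invariants in $M_i$. So $H^1(\Gamma,M_i)=0$, and restriction to $G_{F_S}$ is injective on $V_i$.

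The $\Gamma$-modules $M_i$ are simple, with $\End_{\Gamma}(M_i)=\bbF_2$. They are pairwise non-isomorphic, as the action of $A_3^n$ shows. The image of the evaluation map is a submodule of the semisimple module $\bigoplus_i\Hom(V_i,M_i)$. If it were proper, it would be killed by a non-zero $\Gamma$-map to some $M_i$. Such a map is evaluation at a non-zero element of $V_i$. That element would restrict to zero on $G_{F_S}$, which is impossible.
\end{proof}

\subsubsection{}

Let us construct an admissible $d$. Choose a large $S\supset S_0$ such that the $g_i$ lie in $\calO_S[x]$, with leading coefficients and discriminants in $\calO_S^{\times}$. Let $\sigma\in G_K$ lift the element which Claim \ref{clm characters} attaches to $(d(P_v))_{v\in S}$.

Choose a root $\xi_i$ of $g_i$, taking it in $K$ if $\alpha_i=0$. Then $c_i(\rho):=\rho(\xi_i)-\xi_i$, the difference being taken in the $M_i$-torsor of roots, is a cocycle representing $\alpha_i$. Apply Lemma \ref{lem evaluation} with $V_i$ generated by $\alpha_i$. We get $\tau\in G_{F_S}$ with $c_i(\tau)=c_i(\sigma)$ for all $i$. Then $c_i(\tau\sigma)=0$. So $\tau\sigma$ fixes every $\xi_i$, and it agrees with $\sigma$ on $R_S$.

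By Chebotarev's theorem there is therefore $\frakp\notin S$, with Frobenius $\sigma$ in $R_S$, such that every $g_i$ has a root in $K_{\frakp}$. Let $d$ be given by Claim \ref{clm characters}.

The curve $T_i^d$ has a point at each $v\in S$, coming from $P_v$. It has a point at $\frakp$, coming from the root. At all other places it has good reduction, and hence a point. Thus $\alpha_i\in\Sel(E_i^d)$. By \S\ref{sssec signs}, the global root number of $E_i^d$ is $\prod_{v\in S}\epsilon_{i,v}(d(P_v))=-1$. By Theorem \ref{thm parity}, $d$ is admissible.

\subsubsection{}

Now let $d$ be admissible, and suppose that $V:=\Sel(E_i^d)$ has dimension at least $3$ for some $i$. We will find an admissible $d'$ for which this dimension drops by $2$ and the other Selmer groups do not change. The claim then follows by induction.

Choose a surjective linear map $\phi:V\to M_i$ with $\phi(\alpha_i)=0$. Choose a large $S\supset S_0$ containing the places of bad reduction of all the $E_l^d$. By \S\ref{sssec Sylow} there is $\sigma\in G_K$ which is trivial on $R_S$ and on $M_i$, and has order $3$ on $M_l$ for $l\neq i$. Evaluation at $\sigma$ is a well defined linear map $V\to M_i$. By Lemma \ref{lem evaluation}, after multiplying $\sigma$ by an element of $G_{F_S}$ we may assume that this map is $\phi$.

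Choose $\frakp\notin S$ with Frobenius $\sigma$ in the finite Galois extension of $K$ cut out by $F_S$ and $V$. The localization map $V\to H^1_{\ur}(K_{\frakp},M_i)\cong M_i$ is then $\phi$. Define $d'$ by $\chi_{d'}=\chi_d\chi_{\frakp}$.

\subsubsection{}

For all $l$ and all $v\neq\frakp$ we have $\kappa_v(E_l^{d'})=\kappa_v(E_l^d)$. For $v\in S$ this is because $\chi_{\frakp}$ is trivial at $v$, and otherwise it follows from (a). For $l\neq i$ there is no condition at $\frakp$, by (b). So $\Sel(E_l^{d'})=\Sel(E_l^d)$ for $l\ne i$.

We claim that $\Sel(E_i^{d'})=\ker\phi$. The inclusion $\supset$ is clear. Conversely let $c\in\Sel(E_i^{d'})$. For $b\in V$, the local pairings of $b$ and $c$ sum to zero by global reciprocity, and they vanish at every $v\neq\frakp$. So they vanish at $\frakp$ as well. Since $\phi$ is surjective, the localization of $c$ at $\frakp$ is orthogonal to $H^1_{\ur}(K_{\frakp},M_i)$, and hence is unramified. By (c) it is zero. Thus $c\in V$ and $\phi(c)=0$.

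As $\ker\phi$ contains $\alpha_i$ and has codimension $2$ in $V$, the element $d'$ is as required.

\subsection{Proof of Claim \ref{clm regular}}\label{ssec proof regular}

\subsubsection{}

Let $\chi\in B_{\Sigma}$. The local conditions defining $\Sel(E^{\chi})$ and $\Sel(E)$ agree at the places of $S$, where $\chi$ is trivial. They agree at the places of $\Sigma$ by \S\ref{sssec local}(b), and at all other places by \S\ref{sssec local}(a). This proves (1).

\subsubsection{}

Assume that $\dim\Sel(E)$ is odd. By (1) and Theorem \ref{thm parity}, $L(E^{\chi},q^{-1})=0$ for all $\chi\in B_{\Sigma}$. Enumerate $\Sigma$ as $\frakp_1,\frakp_2,\dots$, and let $B_N$ be generated by $\chi_{\frakp_1},\dots,\chi_{\frakp_N}$. For $\chi\in B_N$ put $$L_N(\chi,u):=\prod_{v\neq\frakp_1,\dots,\frakp_N}Q_v(\chi(v)u^{\deg v})^{-1}=L(E^{\chi},u)\prod_{j=1}^NQ_{\frakp_j}(\chi(\frakp_j)u^{\deg\frakp_j}).$$

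For each $v$ in the first product, $\chi\mapsto\chi(v)$ is a character of $B_N$. So the coefficient of every power of $u$ is a $\bbZ$-linear combination of characters of $B_N$. The second expression shows that only finitely many of these coefficients are non-zero. Since $q$ is odd, $$f_N(\chi):=\frac{d}{du}L_N(\chi,u)\Big|_{u=q^{-1}}$$ is a regular function on $B_N$.

\subsubsection{}

Let $\psi_N$ be any character of $B_{\Sigma}$ which extends the character $\chi\mapsto\chi(\frakp_N)$ of $B_{N-1}$. Writing $\frakp:=\frakp_N$, put $$e_N:=Q_{\frakp}(q_{\frakp}^{-1}\psi_N)=a+b\psi_N,\qquad a:=1+q_{\frakp}^{-1},\quad b:=-a_{\frakp}q_{\frakp}^{-1}.$$ The trace $a_{\frakp}$ is odd, because Frobenius has order $3$ on $E[2]$. So $a\in2\bbZ_2$ and $b\in\bbZ_2^{\times}$. Hence $e_N$ is a unit in the ring of regular functions, with inverse $(a-b\psi_N)/(a^2-b^2)$. In particular the factors $Q_{\frakp_j}(\chi(\frakp_j)u^{\deg\frakp_j})$ do not vanish at $u=q^{-1}$. Therefore $f_N(\chi)\neq0$ if and only if $r(E^{\chi})=1$.

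On $B_{N-1}$ we have $f_N=e_Nf_{N-1}$, since $L_{N-1}(\chi,q^{-1})=0$. So the functions $f_N/(e_1\cdots e_N)$ are compatible with restriction. They define a regular function on $B_{\Sigma}$ with the required support.

\subsection{Proof of Proposition \ref{prop rank}}\label{ssec proof rank}

\subsubsection{}

Fix $\chi_0\in B_{\Sigma}$ and a subgroup $H\subset B_{\Sigma}$ of finite index. Implied constants may depend on $K,E,S,\Sigma,\chi_0,H$, and on nothing else. Let $\Pi_k$ be the set of places of degree $k$. We will use Weil's estimates: $k|\Pi_k|=q^k+O(q^{k/2})$, and
\begin{equation}\label{eq Weil}
\sum_{v\in\Pi_k}\psi(v)\ll\frac{c\,q^{k/2}}{k}
\end{equation}
for a quadratic character $\psi$ whose ramified places have total degree $c\ge1$.

\subsubsection{}

The set $\Sigma$ has positive density and $H$ has finite index. So for infinitely many $m$ there is a set $Y\subset\Sigma\cap\Pi_m$, with $|Y|\gg|\Pi_m|$, such that the $\chi_{\frakp}$ for $\frakp\in Y$ lie in a single coset of $H$. We take such an $m$, sufficiently large. Nothing more is known about $Y$.

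For a tuple $(\frakp_1,\dots,\frakp_{12})\in Y^{12}$, repetitions allowed, the character $$\chi:=\chi_0\chi_{\frakp_1}\cdots\chi_{\frakp_{12}}$$ lies in $\chi_0H$, because $12$ is even. It suffices to show that the average of $r(E^{\chi})$ over all tuples is less than $3$.

\subsubsection{}

Write $L(E^{\chi},u)=\prod_{j=1}^D(1-qe^{\sqrt{-1}\theta_j}u)$ with real $\theta_j$. A place where $\chi$ ramifies has conductor exponent $2$, so $D\le24m+O(1)$. Put $t_k:=\sum_je^{\sqrt{-1}k\theta_j}$, a real number, and put $h:=10m$. The Fej\'er kernel $\sum_{|k|<h}(1-|k|/h)e^{\sqrt{-1}k\theta}$ is non-negative and equals $h$ at $\theta=0$. Summing it over the $\theta_j$ gives
\begin{equation}\label{eq Fejer}
h\cdot r(E^{\chi})\le D+2\sum_{k=1}^{h-1}\Big(1-\frac kh\Big)t_k.
\end{equation}

Let $q_v^{s/2}\lambda_v(s)$ be the sum of the $s$-th powers of the reciprocal roots of $Q_v$, so that $|\lambda_v(s)|\le2$. The logarithmic derivative of the Euler product gives
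\begin{equation}\label{eq explicit}
t_k=-q^{-k/2}\sum_{s\cdot\deg v=k}\deg v\cdot\lambda_v(s)\chi(v)^s.
\end{equation}
The terms with $s\ge3$ contribute $O(q^{-k/6})$.

\subsubsection{}

We turn to the terms with $s=2$. Let $U$ be the space of endomorphisms of trace zero of the rational $2$-adic Tate module of $E$. For $v\notin S$ we have $\lambda_v(2)=\tr(\mathrm{Frob}_v,U)-1$.

The geometric invariants in $U$ commute with the element $\gamma$ of \S\ref{sssec L}, so they lie in the quadratic field $\bbQ_2[\gamma]$. Hence their dimension $\nu$ is $0$ or $1$. If $\nu=1$, then $G_K$ acts on this line through $\pm1$, since it preserves the trace form, which is non-zero there. The action is not trivial, because the Tate module of a big curve is absolutely irreducible. As $U$ is self-dual and pure of weight zero, the trace formula and \cite{De2} give $$j\sum_{v\in\Pi_j\setminus S}\tr(\mathrm{Frob}_v,U)=\nu(-q)^j+O(q^{j/2}).$$ Also $\chi(v)^2=1$ outside $O(1)$ places. So for $k=2j$ the terms with $s=2$ contribute $1-\nu(-1)^j+O(q^{-k/4})$ to \eqref{eq explicit}.

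\subsubsection{}

In the terms with $s=1$, changes at $O(1)$ places cost $O(kq^{-k/2})$. We may therefore replace them by $$b_k:=-kq^{-k/2}\sum_{v\in\Pi_k\setminus S}\lambda_v(1)\chi_0(v)\chi_{\frakp_1}(v)\cdots\chi_{\frakp_{12}}(v).$$ We have $2\sum_{0<j<h/2}(1-2j/h)(1-\nu(-1)^j)=h/2+O(1)$. Thus \eqref{eq Fejer} becomes
\begin{equation}\label{eq rank}
10m\cdot r(E^{\chi})\le29m+2\sum_{k=1}^{h-1}\Big(1-\frac kh\Big)b_k+O(1).
\end{equation}

For $v\notin S$ put $\mu(v):=\bbE_{\frakp\in Y}\,\chi_{\frakp}(v)\in[-1,1]$. The average of $b_k$ over $Y^{12}$ is at most $2kq^{-k/2}\sum_{v\in\Pi_k\setminus S}\mu(v)^{12}$ in absolute value. By Lemma \ref{lem moment} below, this is $O(kq^{-k/2}+m^6q^{-m/4})$, and the sum of these bounds over $k<h$ is $O(1)$. So \eqref{eq rank} shows that the average of $r(E^{\chi})$ is at most $29/10+O(1/m)$. This is less than $3$ for large $m$.

\subsubsection{}

It remains to prove the moment estimate.

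\begin{lemma}\label{lem moment}
For $m$ large and $1\le k\le10m$ we have $$\sum_{v\in\Pi_k\setminus S}\mu(v)^{12}\ll1+m^5q^{k/2-m/4}.$$
\end{lemma}

\begin{proof}
Let $Z$ be the set of $v\in\Pi_k\setminus S$ with $|\mu(v)|>q^{-m/8}$. We treat $Z$ and its complement separately.

For $v\notin S$ let $\pi_v$ generate the prime ideal $v$ of $\calO_S$. For $\frakp\in\Sigma$ we have $\chi_{\frakp}(v)=\chi_{\pi_v}(\frakp)$. Indeed, both sides vanish if $v=\frakp$. Otherwise apply Hilbert reciprocity to $\pi_v$ and an element defining $\chi_{\frakp}$. The latter is a square at the places of $S$, so only the symbols at $v$ and $\frakp$ can be non-trivial, and they are the two sides.

View the $\chi_{\pi_v}$ as functions on $\Pi_m$, with the inner product given by averaging. They have norm at most $1$. By \eqref{eq Weil}, the inner product of $\chi_{\pi_v}$ and $\chi_{\pi_{v'}}$ is $O(mq^{-m/2})$ for distinct $v,v'\in Z$. So their Gram matrix has norm at most $1+O(|Z|mq^{-m/2})$. Now $\mu(v)$ is the inner product of $\chi_{\pi_v}$ with $(|\Pi_m|/|Y|)1_Y$, a function of norm $O(1)$. Therefore $$\sum_{v\in Z}\mu(v)^2\ll1+|Z|mq^{-m/2}\le1+mq^{-m/4}\sum_{v\in Z}\mu(v)^2.$$ For large $m$ this gives $\sum_{v\in Z}\mu(v)^{12}\le\sum_{v\in Z}\mu(v)^2\ll1$.

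For the complement we use the tenth moment $$\sum_{v\in\Pi_k\setminus S}\mu(v)^{10}=\bbE_{(\frakp_1,\dots,\frakp_{10})\in Y^{10}}\sum_{v\in\Pi_k\setminus S}\chi_{\frakp_1}(v)\cdots\chi_{\frakp_{10}}(v).$$ If some place occurs in the tuple an odd number of times, the summand agrees with a ramified character outside at most $10$ places. The inner sum is then $O(mq^{k/2})$ by \eqref{eq Weil}. The other tuples form a proportion $O(|Y|^{-5})=O(m^5q^{-5m})$, and for them the inner sum is $O(q^k)$. Since $k\le10m$, the tenth moment is $O(m^5q^{k/2})$. Outside $Z$ we have $\mu(v)^{12}\le q^{-m/4}\mu(v)^{10}$, and the lemma follows.
\end{proof}

\section{Products of regular functions}\label{sec products}

This last section proves Proposition \ref{prop product}. We write the countable $\bbF_2$-vector space $B$ as an increasing union of finite subgroups $B_N$. A function $B\to\bbF_2$ is a \textbf{polynomial of degree at most $D$} if its restriction to every $B_N$ is one.

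The plan is to connect a point where $f'\neq0$ with points where $f\neq0$ by a configuration along which both functions become $2$-adic analytic functions of one variable.

\subsection{Level sets}

\subsubsection{}

We first describe the level sets of a regular function.

\begin{lemma}\label{lem level}
Let $f$ be regular, let $c\in\bbZ_2$ and let $k\ge1$. Then the indicator function of $A:=\{x\in B: f(x)\equiv c\pmod{2^k}\}$ is a polynomial of degree at most $k2^k$.
\end{lemma}

\begin{proof}
Identify $B_N$ with $\{0,1\}^s$ by choosing a basis. On it $f(x)=\sum_Ic_I\prod_{i\in I}x_i$, where $c_I$ is an $|I|$-fold difference of $f$ at $0$. By \S\ref{sssec differences}, $2^{|I|}$ divides $c_I$. So, modulo $2^k$, the function $f$ is the sum of a finite list of monomials of degree less than $k$, with repetitions.

Each monomial takes the values $0$ and $1$. By Lucas' theorem, the digit of $2^t$ in their sum is their elementary symmetric function of degree $2^t$, modulo $2$. This digit is thus a polynomial of degree at most $k2^t$. The set $A$ is defined by prescribing the digits for $0\le t<k$.
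\end{proof}

\subsubsection{}

We will use the following theorem of Kaufman and Lovett (\cite{KaLo}). It extends to small characteristic a theorem of Green and Tao (\cite{GrTa}).

\begin{theorem}\label{thm KL}
For $D\ge2$ and $\delta>0$ there is an integer $c$ with the following property. Let $Q:\bbF_2^s\to\bbF_2$, with $s$ arbitrary, be a polynomial of degree at most $D$ with $|\bbE(-1)^Q|\ge\delta$. Then $Q=\Phi(Q_1,\dots,Q_c)$ for some function $\Phi:\bbF_2^c\to\bbF_2$ and some polynomials $Q_j$ of degree at most $D-1$.
\end{theorem}

\subsubsection{}

Fix a non-principal ultrafilter $\omega$ on the set of indices $N$. For a bounded function $\varphi:B\to\bbR$, let $\|\varphi\|_N$ be the maximum of $|\bbE_{B_N}\varphi\psi|$ over the characters $\psi$ of $B_N$. Call $\varphi$ \textbf{uniform} if $\lim_{\omega}\|\varphi\|_N=0$. Call it \textbf{periodic} if it factors through a finite quotient of $B$. Both kinds of functions form vector spaces.

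\begin{lemma}\label{lem decomposition}
If $Q:B\to\bbF_2$ is a polynomial of degree at most $D$, then $(-1)^Q$ is the sum of a periodic function and a uniform function.
\end{lemma}

\begin{proof}
For $D\le1$ it is periodic. Let $D\ge2$, and suppose that it is not uniform. Then there is $\delta>0$ such that, for $\omega$-almost all $N$, some linear form $l_N$ on $B_N$ satisfies $|\bbE_{B_N}(-1)^{Q+l_N}|\ge\delta$. Apply Theorem \ref{thm KL} to $Q+l_N$. It shows that $Q|_{B_N}$ is a function of $c+1$ polynomials of degree at most $D-1$, with $c$ independent of $N$.

Taking pointwise limits along $\omega$, we get $Q=\Phi(Q_1,\dots,Q_{c+1})$ on $B$, where the $Q_j$ are polynomials of degree at most $D-1$. By Fourier expansion on $\bbF_2^{c+1}$, the function $(-1)^Q$ is a linear combination of the functions $(-1)^{\sum_{j\in J}Q_j}$. We conclude by induction on $D$.
\end{proof}

\subsubsection{}

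The configurations that we need are provided by the next lemma, whose proof is a standard counting argument.

\begin{lemma}\label{lem clique}
Let $A\subset B$ be a non-empty set whose indicator function is a polynomial of degree at most $D$. There is a coset $C$ of a subgroup of finite index with the following property. For every $x\in C$ and every $r$ there are $y_1,\dots,y_r\in B$ such that $x+y_a+y_b\in A$ for all $a<b$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem decomposition}, the real function $1_A$ is a sum $\varphi+\varphi'$, where $\varphi$ factors through a finite quotient $B/H$ and $\varphi'$ is uniform. A non-zero polynomial of degree at most $D$ on $B_N$ is non-zero on a proportion at least $2^{-D}$ of the points. Passing to the limit along $\omega$, we see that the average of $\varphi$ over $B/H$ is positive. Let $C$ be a coset of $H$ on which $\varphi$ takes a value $\beta>0$.

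Let $x\in C$, and take $N$ with $x\in B_N$. For functions $u,u':B_N\to[-1,1]$, Fourier expansion and Parseval's identity give
\begin{equation}\label{eq cut}
|\bbE_{y,y'\in B_N}\,\varphi'(x+y+y')u(y)u'(y')|\le\|\varphi'\|_N.
\end{equation}
Consider $$\bbE_{y_1,\dots,y_r\in B_N}\prod_a1_H(y_a)\prod_{a<b}1_A(x+y_a+y_b).$$ Replace the factors $1_A$ by $\varphi$, one pair $(a,b)$ at a time. When all variables other than $y_a,y_b$ are fixed, the remaining factors form a bounded function of $y_a$ times a bounded function of $y_b$. By \eqref{eq cut}, each replacement therefore changes the average by $O(\|\varphi'\|_N)$. So the limit of the average along $\omega$ is $[B:H]^{-r}\beta^{r(r-1)/2}$, which is positive.
\end{proof}

\subsection{Sequences}

\subsubsection{}

For a sequence $F:\bbZ_{\ge0}\to\bbZ_2$ put $(\Delta F)(j):=F(j+1)-F(j)$. Call $F$ \textbf{regular} if $\Delta^iF$ takes values in $2^i\bbZ_2$ for every $i$.

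\begin{lemma}\label{lem analytic}
If a regular sequence is non-zero at one even integer, then it is non-zero at all but finitely many even integers.
\end{lemma}

\begin{proof}
By Newton's formula, $F(2t)=\sum_ic_i\binom ti$ with $c_i=((2\Delta+\Delta^2)^iF)(0)$. Expanding the power shows that $4^i$ divides $c_i$. So $c_i/i!$ tends to $0$ in $\bbQ_2$, and $F(2t)$ is given by a power series in $t$ which converges on $\bbZ_2$. By Strassmann's theorem, a non-zero such series has finitely many zeros in $\bbZ_2$.
\end{proof}

\subsection{Proof of Proposition \ref{prop product}}

\subsubsection{}

Let $c$ be a non-zero value of $f$, and choose $k\ge1$ with $c\notin2^k\bbZ_2$. Let $A$ be the set of Lemma \ref{lem level}, and let $C$ be the coset which Lemma \ref{lem clique} attaches to it. The support of $f'$ is dense, so we can fix $x\in C$ with $f'(x)\neq0$.

\subsubsection{}

Let $s\ge2$. Take $y_1,\dots,y_r$ as in Lemma \ref{lem clique}, with $r$ very large compared to $s$. Colour each set $I$ of at most $s$ indices by the residues modulo $2^s$ of $f$ and $f'$ at the point $x+\sum_{a\in I}y_a$. By Ramsey's theorem we may renumber so that, for $I\subset\{1,\dots,s\}$, the colour depends only on $|I|$. For $0\le j\le s$ put $$F_s(j):=f(x+y_1+\dots+y_j),\qquad F_s'(j):=f'(x+y_1+\dots+y_j).$$ Then $F_s(2)\equiv c\pmod{2^k}$ and $F_s'(0)=f'(x)$. For $i+j\le s$ we have $$(\Delta^iF_s)(j)\equiv(\partial_{y_{j+1}}\cdots\partial_{y_{j+i}}f)(x+y_1+\dots+y_j)\pmod{2^s}.$$ By \S\ref{sssec differences}, $(\Delta^iF_s)(j)$ is therefore divisible by $2^i$. The same holds for $F_s'$.

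\subsubsection{}

Since $\bbZ_2$ is compact, along some sequence $s\to\infty$ the $F_s$ and the $F_s'$ converge pointwise. The limits $F$ and $F'$ are regular sequences, with $F(2)\neq0$ and $F'(0)\neq0$. By Lemma \ref{lem analytic} there is an even $j$ with $F(j)F'(j)\neq0$. Then $F_s(j)F_s'(j)\neq0$ for some $s$, and this number is a value of $ff'$. \qed

\end{document}
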